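\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{theorem}

\theoremstyle{change}
\newtheorem{definition}{Definition:}[section]
\newtheorem{theorem}[definition]{Theorem:}
\newtheorem{proposition}[definition]{Proposition:}
\newtheorem{lemma}[definition]{Lemma:}
\newtheorem{corollary}[definition]{Corollary:}
{\theorembodyfont{\rmfamily} \newtheorem{remark}[definition]{Remark:}}
{\theorembodyfont{\rmfamily} \newtheorem{example}[definition]{Example:}}
\newenvironment{proof}{{\bf Proof:}}{\qquad \hspace*{\fill} $\Box$}

\newcommand{\ep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\EM}{\mathcal{E}_{\mathrm{M}}}

\begin{document}

\title{Classification of expanding and expansive time-dependent dynamics}
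\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Shub--Gromov classification of expanding maps to time-dependent systems. Consider a sequence of $C^1$-maps between closed Riemannian manifolds of bounded diameter, with derivatives that are uniformly expanding and uniformly bounded. We prove that it is equi-conjugate to a sequence of affine coverings between infra-nilmanifolds. Nothing is assumed about curvature, volume or topology. Every infra-nilmanifold occurs, including those which admit no expanding map, and neither the bound on the diameters nor the bound on the derivatives can be omitted. We also show that one sufficiently expanding map of polynomial distortion onto a manifold of diameter one forces its domain to be homeomorphic to an infra-nilmanifold. Finally, we classify the equicontinuous strongly uniformly expansive systems on closed manifolds, which yields a full variational principle for them.
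\end{abstract}

\section{Introduction}

Expanding maps of closed manifolds are completely understood up to topological conjugacy. By the work of Shub \cite{Shu}, Franks \cite{Fra} and Gromov \cite{Gro}, each of them is conjugate to an affine endomorphism of an infra-nilmanifold. Coven and Reddy \cite{CRe} and Hiraide \cite{Hir} carried this over to positively expansive maps. In the theory of nonautonomous dynamical systems (NDS), where a sequence of maps $f_n:X_n\to X_{n+1}$ replaces the iteration of one map, expanding systems are again the basic examples. Their statistical properties and their entropy are well studied, see for instance \cite{Ka1,Ka2,OSY}.

Much less is known about their classification. Kawan \cite{Ka2} constructed an equi-conjugacy to an autonomous system for expanding maps of one manifold which all induce the same endomorphism of the fundamental group. Castro, Rodrigues and Varandas \cite{CRV} proved stability of sequences of expanding maps under small perturbations. Both results compare a system with a model that is given in advance. Kawan also proposed strong uniform expansivity as the time-dependent form of positive expansivity, and showed that such systems expand suitable metrics. These results leave open which expanding and expansive time-dependent systems exist, and on which spaces. The present paper answers this question.

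Our main result (Theorem \ref{thm_main}) concerns $C^1$-maps $f_n:M_n\to M_{n+1}$ between closed connected Riemannian manifolds of equal dimension such that
\begin{equation}\label{eq_hyp}
  \lambda|v|\le|\rmD f_n(v)|\le L|v| \quad\mbox{and}\quad \diam M_n\le L
\end{equation}
for all $n$ and all tangent vectors $v$, with constants $1<\lambda\le L$. It states that every such system is equi-conjugate to a tower of coverings
\[
  \Gamma_0\backslash G\to\Gamma_1\backslash G\to\Gamma_2\backslash G\to\cdots
\]
of infra-nilmanifolds, each carrying a metric that is left-invariant on the nilpotent Lie group $G$. The conjugating maps and their inverses are H\"older continuous, uniformly in $n$. The manifolds $M_n$ may be pairwise non-homeomorphic, they may collapse, and their curvature may be unbounded.

The answer differs from the autonomous one. \emph{Every} infra-nilmanifold is the initial space of a system satisfying \eqref{eq_hyp} (Theorem \ref{thm_real}), although some admit no expanding map. Thus, up to homeomorphism, time-dependent expansion characterizes the infra-nilmanifolds. The topological part of this statement is visible after finitely many steps: a closed manifold $M$ is homeomorphic to an infra-nilmanifold as soon as one map $f$ onto a closed manifold of diameter one satisfies $\lambda|v|\le|\rmD f(v)|\le\lambda^a|v|$ with $\lambda\ge\lambda_0(M,a)$ (Theorem \ref{thm_one}).

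The method does not need a differentiable structure. We use it to show that equicontinuous strongly uniformly expansive systems on closed topological manifolds, and on more general time-varying spaces, are equi-conjugate to algebraic towers which do not collapse (Theorem \ref{thm_sue}). For all of them the topological entropy is the growth rate of the degree and is attained by an invariant sequence of measures.

The classical proof starts from the polynomial growth of the fundamental group. This is not available here. The usual volume count controls $\pi_1(M_n)$ only up to radius $\lambda^n$, and only relative to a generating set of unknown size. We use instead the structure theorem for approximate groups of Breuillard, Green and Tao \cite{BGT}. Combined with simple connectivity of the universal cover, it shows that a deck transformation which is short in the Lie algebra of $G$ is also short geometrically. An iteration backward in time makes this estimate uniform in $n$. The conjugacy is then obtained by rounding the points of $G$ to finer and finer lattices. The idea of combining \cite{BGT} with simple connectivity or short presentations is due to earlier authors. It appears in Benjamini, Finucane and Tessera \cite{BFT}, in Zamora's work on limits of almost homogeneous spaces \cite{Zam}, and in \cite{EHu,TTo}. Proposition \ref{prop_key} is a result of this type, and we derive it directly from \cite{BGT}.

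Section \ref{sec_prelim} fixes notation and states the results we quote. Sections \ref{sec_norms} and \ref{sec_actions} contain the estimates for nilpotent groups and for actions on simply connected spaces. In Section \ref{sec_towers} we construct the conjugacy in an abstract setting. This construction is applied to expanding systems in Section \ref{sec_expanding} and to expansive systems in Section \ref{sec_sue}.

\section{Preliminaries}\label{sec_prelim}

We use the notation of \cite{Ka2}. An \emph{NDS} $(X_\infty,f_\infty)$ consists of compact metric spaces $X_n$ and continuous maps $f_n:X_n\to X_{n+1}$, $n\ge0$. We put $f_k^n:=f_{k+n-1}\circ\cdots\circ f_k$. A family of maps is \emph{equicontinuous} if its members have a common modulus of uniform continuity. A \emph{conjugacy} between $(X_\infty,f_\infty)$ and $(Y_\infty,g_\infty)$ is a sequence of homeomorphisms $\pi_n:X_n\to Y_n$ with $\pi_{n+1}\circ f_n=g_n\circ\pi_n$. It is an \emph{equi-conjugacy} if $(\pi_n)$ and $(\pi_n^{-1})$ are equicontinuous. The cardinality of a set $A$ is $\#A$.

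All nilpotent Lie groups $G$ are connected and simply connected, so that $\log:G\to\g$ is a diffeomorphism onto the Lie algebra. We use the following facts from \cite[Ch.~II]{Rag}. A discrete subgroup of $G$ is a (cocompact) lattice iff its Hirsch length is $\dim G$. Homomorphisms from a lattice to a nilpotent Lie group extend uniquely to $G$. Every finitely generated torsion-free nilpotent group is a lattice in a unique $G$, its Malcev completion.

Let $F$ be a finite group of automorphisms of $G$. The group $G\rtimes F$ acts on $G$ by the \emph{affine} maps $g\mapsto b\,\beta(g)$, and $\beta$ is called the linear part. If $\Gamma\subset G\rtimes F$ is discrete, cocompact and torsion-free (equivalently, acts freely), then $\Gamma\backslash G$ is an \emph{infra-nilmanifold}. The groups $\Gamma$ arising in this way are exactly the finitely generated torsion-free virtually nilpotent groups. Moreover, every isomorphism between two of them is conjugation by an affine isomorphism. We refer to the last fact as \emph{Bieberbach rigidity}, see \cite{Dek,LRa}.

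\begin{definition}\label{def_alg}
Let $\Gamma_0\subset\Gamma_1\subset\cdots\subset G\rtimes F$ define infra-nilmanifolds $Q_n=\Gamma_n\backslash G$. Let $|\cdot|_n$ be $F$-invariant Euclidean norms on $\g$, let $e_n$ be the associated left-invariant Riemannian distances on $G$, and give $Q_n$ the quotient of $e_n$. The natural projections $Q_n\to Q_{n+1}$ form an \emph{algebraic expanding NDS} if there are $\kappa>1$ and $C$ such that for all $n$ and $v,w\in\g$,
\[
  \kappa|v|_n\le|v|_{n+1}\le C|v|_n,\qquad |[v,w]|_n\le C|v|_n|w|_n,\qquad \diam Q_n\le C.
\]
It is \emph{non-collapsed} if $e_n(g,\gamma g)$ has a positive lower bound over all $n$, $g\in G$ and $\gamma\in\Gamma_n\setminus\{1\}$.
\end{definition}

The second condition implies that the sectional curvatures of the $Q_n$ are uniformly bounded.

We need two results from group theory. For group elements $u_1,\ldots,u_k$ and $N_1,\ldots,N_k\in\N$, let $P(u;N)$ be the set of all products of the $u_i^{\pm1}$ in which, for each $i$, the letters $u_i^{\pm1}$ occur at most $N_i$ times. The following is \cite[Thm.~2.10]{BGT} combined with Ruzsa's covering lemma.

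\begin{theorem}\label{thm_bgt}
For every $K$ there is $J\in\N$ with the following property. Let $A$ be a finite subset of a group with $1\in A=A^{-1}$ and $A^2\subset YA$ for some $Y\subset A^2$ with $\#Y\le K$. Then there are a finite subgroup $H$, elements $u_1,\ldots,u_k$ normalizing $H$, $k\le J$, and a set $P=P(u;N)$ such that
\begin{enumerate}
\item[(i)] $\langle H,u_1,\ldots,u_k\rangle/H$ is nilpotent of step at most $J$;
\item[(ii)] $HP\subset A^4$, and $A\subset Y'HP^2$ for some $Y'\subset A$ with $\#Y'\le J$.
\end{enumerate}
\end{theorem}

The second result is due to Macbeath, see \cite[Thm.~I.8.10]{BHa}.

\begin{theorem}\label{thm_mac}
Let a group $\Lambda$ act by homeomorphisms on a simply connected space $X$, and let $U$ be open and path-connected with $\Lambda U=X$. Then $\Lambda$ is presented by the generating set $S=\{\gamma:\gamma U\cap U\ne\emptyset\}$ and the relations of the form $ab=c$ that hold between elements of $S$.
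\end{theorem}

\section{Norms on nilpotent groups}\label{sec_norms}

In this section we collect estimates whose constants do not depend on the shape of a lattice. Estimates of this kind are familiar from \cite{BGr}. We include the proofs.

A norm on $\g$ is called a \emph{Lie norm} if $\|[v,w]\|\le\|v\|\|w\|$. For $g\in G$ we write $\|g\|:=\|\log g\|$, so that $\|g^t\|=|t|\|g\|$ for $t\in\R$. Suppose that a finite symmetric set $\Sigma\subset G$ generates a lattice. Then $\log\Sigma$ generates $\g$. Hence the convex hull of $\log\Sigma$ and all iterated brackets of its elements is the unit ball of a Lie norm, which we denote by $\|\cdot\|_\Sigma$.

\begin{lemma}\label{lem_norm}
For each $D\in\N$ there is $C$ such that the following holds whenever $\dim G\le D$, $\|\cdot\|$ is a Lie norm, $\Sigma$ is as above and $T\ge1$.
\begin{enumerate}
\item[(i)] $\|g_1\cdots g_m\|\le C(s+s^D)$, where $s=\|g_1\|+\cdots+\|g_m\|$.
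\item[(ii)] If $Y\subset G$ satisfies $\|y\|\le T$ for all $y\in Y$ and $\|y^{-1}y'\|>1$ for all $y\ne y'$ in $Y$, then $\#Y\le CT^{D^2}$.
\item[(iii)] If $\|g\|\le T$ for all $g\in\Sigma$, then $\|\cdot\|\le T^D\|\cdot\|_\Sigma$.
\item[(iv)] For every $g\in G$ there is $\gamma\in\langle\Sigma\rangle$ with $\|\gamma^{-1}g\|_\Sigma\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $v_i=\log g_i$. By the Baker--Campbell--Hausdorff formula in Dynkin's form, $\log(g_1\cdots g_m)$ is a linear combination of the brackets $[v_{i_1},[\ldots,v_{i_j}]]$ with $j\le D$. The coefficient of such a bracket depends only on the relative order of $i_1,\ldots,i_j$, so it is bounded in terms of $D$. The terms of degree $j$ therefore contribute at most $Cs^j$.

(ii) By (i) there is $\ep=\ep(D)\in(0,1]$ such that the sets $y\cdot\{\|g\|\le\ep\}$, $y\in Y$, are disjoint. They lie in $\{\|g\|\le CT^D\}$. Haar measure is Lebesgue measure in logarithmic coordinates, and we compare volumes.

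(iii) All nonzero iterated brackets of elements of $\log\Sigma$ have length at most $D$, and hence norm at most $T^D$.

(iv) Let $G=G^1\supset G^2\supset\cdots$ be the lower central series. The vector space $G^j/G^{j+1}$ has a basis represented by group commutators $b_i$ of weight $j$ in elements of $\Sigma$. By (i), $\|b_i\|_\Sigma\le C$. If $g\in G^j$ has coordinates $t_i$ in this basis, then
\[
  g=\gamma_jg'w_j,\qquad \gamma_j=\prod_i b_i^{\lfloor t_i\rfloor},\quad w_j=\prod_i b_i^{t_i-\lfloor t_i\rfloor},\quad g'\in G^{j+1}.
\]
Iterating, we write any $g\in G$ as $\gamma_1\cdots\gamma_D\,w_D\cdots w_1$ and apply (i).
\end{proof}

Let $|\cdot|$ be a Euclidean norm with $|[v,w]|\le A|v||w|$, and let $e$ be the associated left-invariant distance. Applying (i) to $A|\cdot|$ and to fine subdivisions of a shortest path, we obtain
\begin{equation}\label{eq_riem}
  e(g,g')\le|\log(g^{-1}g')|\le C(A,D)\left(e(g,g')+e(g,g')^D\right).
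\end{equation}

\begin{lemma}\label{lem_free}
Let $\Delta$ be the free nilpotent group of step $c$ on $x_1,\ldots,x_k$, with Malcev completion $\hat\Delta$. Let $N_i\in\N$ and $\Sigma=\{x_1^{\pm N_1},\ldots,x_k^{\pm N_k}\}$. Every $z\in\Delta$ with $\|z\|_\Sigma\le t$ is a product of at most $C(k,c,t)$ elements $x_i^m$ with $|m|\le N_i$.
\end{lemma}

\begin{proof}
Suppose that $z$ lies in the $j$-th term $\Delta^j$ of the lower central series. The basic commutators $w$ of weight $j$ generate $\Delta^j/\Delta^{j+1}$ and form a basis of $\hat\Delta^j/\hat\Delta^{j+1}$. Write $z\equiv\prod_w w^{n_w}$ modulo $\Delta^{j+1}$. Let $\theta$ be the automorphism of $\hat\Delta$ with $\theta(x_i)=x_i^{N_i}$. Then $\theta^{-1}(z)$ lies in a compact set depending only on $k,c,t$. If $w$ has the letters $x_{i_1},\ldots,x_{i_j}$, it follows that $|n_w|\le CN_{i_1}\cdots N_{i_j}$.

Expanding $n_w$ in the mixed radix $N_{i_1},\ldots,N_{i_j}$, we write it as a sum of boundedly many products $m_1\cdots m_j$ of integers with $|m_l|\le N_{i_l}$. Modulo $\Delta^{j+1}$, the element $w^{m_1\cdots m_j}$ is obtained from $w$ by raising the $l$-th letter to the power $m_l$ for each $l$. So there is a product $p$ of boundedly many permitted factors with $p^{-1}z\in\Delta^{j+1}$. By Lemma \ref{lem_norm}(i), $\|p^{-1}z\|_\Sigma$ is again bounded. We repeat this for $j=1,\ldots,c$.
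\end{proof}

\section{Actions on simply connected spaces}\label{sec_actions}

In this section we compare the displacement of a deck transformation with its size in the Lie algebra, under a growth condition at a single scale.

\begin{definition}
Let $(X,d)$ be a metric space with base point $o$, and let $L\ge1$. An isometric action of a group $\Lambda$ on $X$ is \emph{$L$-tame} if
\begin{enumerate}
\item[(i)] $X$ is simply connected, closed balls are compact and open balls are path-connected;
\item[(ii)] any $x,y\in X$ are joined by a chain of at most $L(1+d(x,y))$ steps, each of length at most $1$;
\item[(iii)] the action is free and properly discontinuous, and every point is within distance $L$ of $\Lambda o$.
\end{enumerate}
\end{definition}

For such an action we put $\ell(\gamma):=d(o,\gamma o)$ and $\Lambda(R):=\{\gamma:\ell(\gamma)\le R\}$. We denote by $S$ the finite generating set given by Theorem \ref{thm_mac} for the open ball $U$ of radius $L+2$ around $o$. Approximating the points of a chain by points of $\Lambda o$, we find
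\begin{equation}\label{eq_word}
  S\subset\Lambda(2L+4),\qquad \Lambda(R)\subset S^{\lfloor L(1+R)\rfloor}.
\end{equation}
If $\Lambda'$ is a subgroup, the sets $S^j\Lambda'$ increase strictly until they exhaust $\Lambda$. Hence $S^j$ meets at least $\min\{j+1,[\Lambda:\Lambda']\}$ cosets. In particular, a subgroup of index at most $J$ acts $L'$-tamely, where $L'$ depends only on $L$ and $J$.

Part (i) of the next proposition is essentially contained in \cite{BGT}. Simple connectivity is needed for part (ii).

\begin{proposition}\label{prop_key}
For all $L,E,t\ge1$ there is $R_*=R_*(L,E,t)$ with the following property. Suppose that $\Lambda$ acts $L$-tamely and that
\begin{equation}\label{eq_growth}
  \#\Lambda(R)\le R^E\,\#\Lambda(2)
\end{equation}
for one $R\ge R_*$. Then:
\begin{enumerate}
\item[(i)] $\Lambda$ has a finite-by-nilpotent normal subgroup whose index is bounded in terms of $E$.
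\item[(ii)] If a homomorphism $\rho$ with finite kernel maps $\Lambda$ onto a lattice in a nilpotent Lie group $G$, then for all $\gamma\in\Lambda$,
\[
  \|\rho(\gamma)\|_{\rho(S)}\le t\quad\Rightarrow\quad\ell(\gamma)\le R.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We write $C$ for constants depending only on $L,E,t$, and assume that $R$ is large compared with all of them. There are three steps.

\emph{Step 1.} Put $K:=5^{5E}$. By \eqref{eq_growth} and the pigeonhole principle there is $r\in[R^{1/4},R^{1/2}]$ with $\#\Lambda(5r)\le K\#\Lambda(r)$. Let $A:=\Lambda(2r)$, and let $Y\subset A^2$ be maximal such that the sets $y\Lambda(r)$, $y\in Y$, are disjoint. Then $\#Y\le K$ and $A^2\subset YA$. We apply Theorem \ref{thm_bgt} and put $\Lambda':=\langle H,u_1,\ldots,u_k\rangle$. The set $A$ contains $S^J$ and meets at most $J$ cosets of $\Lambda'$. Hence $[\Lambda:\Lambda']\le J$, and the normal core of $\Lambda'$ proves (i).

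We append the elements of $Y'\cap\Lambda'$ to the list of the $u_i$, with $N_i=1$. With the enlarged list we have $k\le2J$ and
\begin{equation}\label{eq_prog}
  \Lambda'(2r)\subset HP^2,\qquad H\subset\Lambda'(8r),\qquad u_i^m\in\Lambda'(8r)\mbox{ for }|m|\le N_i.
\end{equation}

\emph{Step 2.} Take $\Delta$ and $\Sigma$ as in Lemma \ref{lem_free}, with $c=J$. Let $\phi:\Delta\to\Lambda'/H$ be the epimorphism with $\phi(x_i)=u_iH$. We show that $\ker\phi$ is generated by finitely many elements $z$ with $\|z\|_\Sigma\le C$.

The group $\Lambda'$ acts $L'$-tamely with $L'\le C$. Let $S'$ be its generating set and $\Omega:=(S')^{\lfloor L'(1+8r)\rfloor}$. By \eqref{eq_word} and \eqref{eq_prog},
\[
  \Lambda'(8r)\subset\Omega\subset\Lambda'(2r)^C\subset HP^{2C}.
\]
Since $\|x_i\|_\Sigma\le1/N_i$, Lemma \ref{lem_norm}(i) shows that the elements of $P(x;N)$ have bounded norm. So for each $\gamma\in\Omega$ we can choose $\tilde\gamma\in\Delta$ with
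\begin{equation}\label{eq_lift}
  \phi(\tilde\gamma)=\gamma H,\qquad\|\tilde\gamma\|_\Sigma\le C.
\end{equation}
Let $Z$ be the normal closure in $\Delta$ of the elements
\begin{equation}\label{eq_rel}
  \tilde a\,\tilde b\,(\widetilde{ab})^{-1}\quad(a,b,ab\in\Omega),\qquad\tilde u_ix_i^{-1}\quad(1\le i\le k),\qquad\tilde h\quad(h\in H).
\end{equation}
These have bounded norm and lie in $\ker\phi$. By Theorem \ref{thm_mac}, the map $s\mapsto\tilde sZ$ on $S'$ extends to a homomorphism $\psi:\Lambda'\to\Delta/Z$. Induction on the word length gives $\psi(\gamma)=\tilde\gamma Z$ for all $\gamma\in\Omega$. In particular, $\psi$ is trivial on $H$ and $\psi(u_i)=x_iZ$. Thus the projection $\Delta\to\Delta/Z$ factors through $\phi$, and $Z=\ker\phi$. As a group, $Z$ is generated by the elements \eqref{eq_rel} and their iterated commutators with the $x_i^{\pm1}$. Only commutators of weight at most $J$ are nontrivial, so all these generators have bounded norm.

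\emph{Step 3.} We prove (ii). Since $G$ is torsion-free, $\rho$ is trivial on $H$. Hence $\rho\circ\phi$ is defined, and it extends to an epimorphism $\Phi:\hat\Delta\to G$. In particular, $\dim G\le C$. The Hirsch length of $Z$ is $\dim\hat\Delta-\dim G$, so $Z$ is a lattice in $\ker\Phi$. Step 2 and Lemma \ref{lem_norm}(iii),(iv), applied in $\ker\Phi$, give
\begin{equation}\label{eq_ker}
  \ker\Phi\subset Z\cdot\{w\in\hat\Delta:\|w\|_\Sigma\le C\}.
\end{equation}
Let $\|\cdot\|'$ be the quotient of $\|\cdot\|_\Sigma$ under the differential of $\Phi$. It is a Lie norm on $\g$. Each $s\in S$ has a power $s^j\in\Lambda'(8r)$ with $1\le j\le J$, so $\|\rho(s)\|'\le C$ by \eqref{eq_lift}. Lemma \ref{lem_norm}(iii) yields $\|\cdot\|'\le C\|\cdot\|_{\rho(S)}$.

Now let $\|\rho(\gamma)\|_{\rho(S)}\le t$. Write $\gamma=a\gamma'$ with $a\in S^J$ and $\gamma'\in\Lambda'$. Then $\|\rho(\gamma')\|'\le C$, that is, $\rho(\gamma')=\Phi(w)$ with $\|w\|_\Sigma\le C$. Any $z\in\Delta$ with $\phi(z)=\gamma'H$ lies in $(\ker\Phi)w$. By \eqref{eq_ker} we can change $z$ by an element of $Z$ so that $\|z\|_\Sigma\le C$. By Lemma \ref{lem_free} and \eqref{eq_prog}, $\gamma'$ is a product of at most $C$ elements of $\Lambda'(8r)$. Therefore $\ell(\gamma)\le Cr\le CR^{1/2}\le R$.
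\end{proof}

\section{Linearization of expanding towers}\label{sec_towers}

Lifted to the universal cover, an NDS of covering maps becomes an increasing sequence of groups acting on one space. In this section we linearize such sequences.

\begin{definition}
An \emph{expanding tower} consists of a space $X$ with base point $o$, metrics $d_n$ inducing its topology, and groups of homeomorphisms $\Gamma_0\subset\Gamma_1\subset\cdots$ such that, with constants $1<\lambda\le L$:
\begin{enumerate}
\item[(T1)] $\Gamma_n$ acts $L$-tamely on $(X,d_n)$;
\item[(T2)] $\lambda d_n\le d_{n+1}\le L(1+d_n)$, and the identity maps $(X,d_n)\to(X,d_{n+1})$ are equicontinuous;
\item[(T3)] the closed unit $d_0$-ball around $o$ is covered by at most $L^{n+1}$ closed unit $d_n$-balls.
\end{enumerate}
\end{definition}

Fix an expanding tower and put $\Gamma:=\bigcup_n\Gamma_n$ and $\ell_n(\gamma):=d_n(o,\gamma o)$. The indices $[\Gamma_n:\Gamma_0]$ are finite, because all actions are proper and cocompact. If $\ell_n(\gamma)\le\lambda^n$, then $\ell_0(\gamma)\le1$. So (T3) implies, for every subgroup $\Gamma'\subset\Gamma_n$,
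\begin{equation}\label{eq_count}
  \#\{\gamma\in\Gamma':\ell_n(\gamma)\le\lambda^n\}\le L^{n+1}\,\#\{\gamma\in\Gamma':\ell_n(\gamma)\le2\}.
\end{equation}

\begin{lemma}\label{lem_rho}
There are a normal subgroup $\Lambda\subset\Gamma$ of finite index, a nilpotent Lie group $G$ and a homomorphism $\rho:\Lambda\to G$ which maps each $\Lambda_n:=\Lambda\cap\Gamma_n$ with finite kernel onto a lattice.
\end{lemma}

\begin{proof}
By \eqref{eq_count} and Proposition \ref{prop_key}(i) there is $J$ such that, for all large $n$, $\Gamma_n$ has a finite-by-nilpotent normal subgroup of index at most $J$. There are only finitely many such subgroups, since $\Gamma_n$ is finitely generated. Intersecting one of them with $\Gamma_{n-1}$ gives such a subgroup of $\Gamma_{n-1}$. By K\"onig's lemma we can choose one, $\Lambda_n$, for each $n$ so that $\Lambda_{n+1}\cap\Gamma_n=\Lambda_n$. Let $\Lambda$ be their union.

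The torsion elements of $\Lambda_n$ form a finite normal subgroup $T_n$. The groups $\Lambda_n/T_n$ are finitely generated, torsion-free and nilpotent, and each embeds in the next with finite index. Hence they are lattices in a common Malcev completion $G$.
\end{proof}

From now on $C$ denotes constants which may depend on the tower, but not on $n$. The groups $\Lambda_n$ act $L'$-tamely on $(X,d_n)$ with $L'$ independent of $n$. Let $S_n$ and $\Lambda_n(R)$ refer to these actions, and put $\|\cdot\|_n:=\|\cdot\|_{\rho(S_n)}$ and $D:=\max\{1,\dim G\}$. From \eqref{eq_word} and Lemma \ref{lem_norm}(i) we get
\begin{equation}\label{eq_easy}
  \|\rho(\gamma)\|_n\le C(1+\ell_n(\gamma))^D\quad\mbox{for }\gamma\in\Lambda_n.
\end{equation}
By (T2), $\ell_{n+1}\le C$ on $S_n$. So \eqref{eq_easy} and Lemma \ref{lem_norm}(iii) give
\begin{equation}\label{eq_lip}
  \|\cdot\|_{n+1}\le C\|\cdot\|_n.
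\end{equation}

We need a converse of \eqref{eq_easy} that is uniform in $n$. The bound \eqref{eq_count} is useful only at radii that grow exponentially with $n$. In the next proof we exchange large radii at late times for bounded radii at earlier times.

\begin{lemma}\label{lem_unif}
For every $t\ge1$ there is $R(t)$ such that for all $n\ge0$ and $\gamma\in\Lambda_n$,
\[
  \|\rho(\gamma)\|_n\le t\quad\Rightarrow\quad\ell_n(\gamma)\le R(t).
\]
\end{lemma}

\begin{proof}
Let $n\ge0$, $k\ge1$ and $m=n+2k$. Choose a maximal set $Y\subset\Lambda_n(\lambda^k)$ with $\|\rho(y^{-1}y')\|_m>1$ for all $y\ne y'$ in $Y$. By (T2), $\ell_m\le(2L)^{2k}\lambda^k$ on $\Lambda_n(\lambda^k)$. Hence \eqref{eq_easy} and Lemma \ref{lem_norm}(ii) give
\[
  \#Y\le\lambda^{Ek},
\]
with $E$ depending only on the tower. We enlarge $E$ so that $\lambda^E\ge L^3$, and fix $k_0\in\N$ with $\lambda^{k_0}\ge R_*(L',E,t)$. Call a pair $(n,k)$ \emph{good} if $\#\Lambda_n(\lambda^k)\le\lambda^{Ek}\#\Lambda_n(2)$. We claim that for $k\ge k_0$,
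\begin{equation}\label{eq_half}
  (n+2k,2k)\mbox{ is good}\quad\Rightarrow\quad(n,k)\mbox{ is good}.
\end{equation}
Indeed, for each $\gamma\in\Lambda_n(\lambda^k)$ there is $y\in Y$ with $\|\rho(y^{-1}\gamma)\|_m\le1$. Proposition \ref{prop_key}(ii), applied to $\Lambda_m$, gives $\ell_m(y^{-1}\gamma)\le\lambda^{2k}$. Hence $\ell_n(y^{-1}\gamma)\le1$. As $y^{-1}\gamma\in\Lambda_n$, we obtain $\Lambda_n(\lambda^k)\subset Y\Lambda_n(2)$, which proves \eqref{eq_half}.

Given $n$, put $k_j:=2^jk_0$ and $n_j:=n+2k_j-2k_0$. Then $n_0=n$ and $n_{j+1}=n_j+2k_j$. For large $j$ we have $k_j\le n_j$ and $n_j+1\le3k_j$, so $(n_j,k_j)$ is good by \eqref{eq_count}. Applying \eqref{eq_half} $j$ times, we see that $(n,k_0)$ is good. Proposition \ref{prop_key}(ii) now gives the assertion with $R(t)=\lambda^{k_0}$.
\end{proof}

\begin{theorem}\label{thm_tower}
For every expanding tower there are a homeomorphism $\sigma:G\to X$ and norms $|\cdot|_n$ such that the groups $\sigma^{-1}\Gamma_n\sigma$ define an algebraic expanding NDS. The maps $\sigma:(G,e_n)\to(X,d_n)$ are equicontinuous, and so are their inverses. If $d_{n+1}\le Ld_n$ for all $n$, both families are uniformly H\"older continuous at distances at most $1$.
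\end{theorem}

\begin{proof}
The proof has four steps.

\emph{Step 1.} We construct $\sigma$. Let $C_0$ be the constant of Lemma \ref{lem_norm}(iv). Call $\gamma\in\Lambda_n$ an \emph{$n$-approximation} of $g\in G$ if $\|\rho(\gamma)^{-1}g\|_n\le C_0$. Choose an $n$-approximation $\gamma_n$ of $g$ for every $n$. By \eqref{eq_lip} and Lemma \ref{lem_norm}(i), $\|\rho(\gamma_n^{-1}\gamma_{n+1})\|_{n+1}\le C$. Lemma \ref{lem_unif} gives $d_{n+1}(\gamma_no,\gamma_{n+1}o)\le C$, and therefore
\[
  d_n(\gamma_mo,\gamma_{m+1}o)\le C\lambda^{n-m}\quad\mbox{for }m\ge n.
\]
So $\sigma(g):=\lim_m\gamma_mo$ exists. It does not depend on the choices, as one sees by interlacing two sequences. Moreover,
\begin{equation}\label{eq_approx}
  d_n(\sigma(g),\gamma_no)\le C.
\end{equation}
For $\gamma\in\Lambda$ and large $n$, $\gamma\gamma_n$ is an $n$-approximation of $\rho(\gamma)g$. Thus
\begin{equation}\label{eq_equiv}
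  \sigma(\rho(\gamma)g)=\gamma\sigma(g),\qquad\sigma(1)=o.
\end{equation}

\emph{Step 2.} We show that $\sigma$ is a homeomorphism, with uniform estimates. Replace $g,g'\in G$ by $n$-approximations and use \eqref{eq_approx}. Then Lemma \ref{lem_unif} and \eqref{eq_easy}, respectively, give
\begin{align}
  \|g^{-1}g'\|_n\le t&\quad\Rightarrow\quad d_n(\sigma(g),\sigma(g'))\le C(t),\label{eq_c1}\\
  d_n(\sigma(g),\sigma(g'))\le t&\quad\Rightarrow\quad\|g^{-1}g'\|_n\le C(t).\label{eq_c2}
\end{align}
Let $\|g\|_{n+k}\le1$ and $q=\lfloor\lambda^k\rfloor$. Applying \eqref{eq_c1} to consecutive powers of $g$, we get $d_{n+k}(o,\sigma(g^q))\le Cq$. Hence $d_n(o,\sigma(g^q))\le C$, and \eqref{eq_c2} gives $q\|g\|_n\le C$. This proves
\begin{equation}\label{eq_exp}
  \|\cdot\|_n\le C\lambda^{-k}\|\cdot\|_{n+k}.
\end{equation}
Now use \eqref{eq_c1} and \eqref{eq_c2} at time $n+k$. With \eqref{eq_lip}, (T2) and \eqref{eq_exp} we obtain
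\begin{align}
  \|g^{-1}g'\|_n\le C^{-k}&\quad\Rightarrow\quad d_n(\sigma(g),\sigma(g'))\le C\lambda^{-k},\label{eq_h1}\\
  d_{n+k}(\sigma(g),\sigma(g'))\le1&\quad\Rightarrow\quad\|g^{-1}g'\|_n\le C\lambda^{-k}.\label{eq_h2}
\end{align}
So $\sigma$ is continuous and injective. It is proper by \eqref{eq_c2}. Its image contains $\Lambda o$, which is dense because every point is within $d_0$-distance $L'\lambda^{-n}$ of $\Lambda_no$. Hence $\sigma$ is a homeomorphism.

\emph{Step 3.} We identify $X$ with $G$ by means of $\sigma$. By \eqref{eq_equiv}, $\Lambda$ becomes a dense group of left translations. Each $\gamma\in\Gamma$ normalizes $\Lambda$. So for $h\in\Lambda$ the element $\gamma(hg)\gamma(g)^{-1}$ does not depend on $g$. By continuity the same holds for all $h\in G$, that is,
\[
  \gamma(hg)=\gamma(h)\gamma(1)^{-1}\gamma(g).
\]
This says that $g\mapsto\gamma(1)^{-1}\gamma(g)$ is an automorphism. Thus $\Gamma$ acts by affine maps. The linear parts form a quotient $F$ of the finite group $\Gamma/\Lambda$, and every $\Gamma_n\backslash G$ is an infra-nilmanifold.

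\emph{Step 4.} We construct the Euclidean norms. For all large $n$, every $\beta\in F$ is the linear part of some $\gamma\in\Gamma_n$. As $\gamma$ preserves $d_n$, \eqref{eq_c1} and \eqref{eq_c2} show that $\|g\|_n\le1$ implies $\|\beta(g)\|_n=\|\gamma(1)^{-1}\gamma(g)\|_n\le C$. After enlarging $C$, this holds for all $n$. By John's ellipsoid theorem and averaging over $F$, there are $F$-invariant Euclidean norms $|\cdot|_n'$ that are equivalent to $\|\cdot\|_n$ uniformly in $n$. Fix $\kappa\in(1,\lambda)$ and put
\[
  |v|_n^2:=\sum_{j=0}^n\kappa^{2(n-j)}\left(|v|'_j\right)^2.
\]
Then $|v|_{n+1}\ge\kappa|v|_n$. By \eqref{eq_exp}, $|\cdot|_n$ is still uniformly equivalent to the Lie norm $\|\cdot\|_n$. The other conditions of Definition \ref{def_alg} follow from this equivalence, \eqref{eq_lip} and Lemma \ref{lem_norm}(iv).

By \eqref{eq_riem} and \eqref{eq_h1}, the maps $\sigma:(G,e_n)\to(X,d_n)$ are uniformly H\"older continuous at distances at most $1$. By \eqref{eq_h2} and the equicontinuity in (T2), their inverses are equicontinuous. If $d_{n+1}\le Ld_n$, the hypothesis of \eqref{eq_h2} holds as soon as $d_n(\sigma(g),\sigma(g'))\le L^{-k}$. This gives the H\"older estimate for the inverses.
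\end{proof}

\section{Classification of expanding systems}\label{sec_expanding}

We can now prove the main result.

\begin{theorem}\label{thm_main}
Let $M_n$, $n\ge0$, be closed connected Riemannian manifolds of the same dimension with $\sup_n\diam M_n<\infty$. Let $f_n:M_n\to M_{n+1}$ be $C^1$-maps with
\[
  \lambda|v|\le|\rmD f_n(v)|\le L|v|\quad\mbox{for all }n\ge0\mbox{ and }v\in TM_n,
\]
where $\lambda>1$. Then $(M_\infty,f_\infty)$ is equi-conjugate to an algebraic expanding NDS. The conjugating maps and their inverses are H\"older continuous, with exponent and constant independent of $n$.
\end{theorem}

\begin{proof}
Each $f_n$ is a covering map. Let $p_0:X\to M_0$ be the universal covering. Then $p_n:=f_0^n\circ p_0$ is the universal covering of $M_n$, and the deck groups $\Gamma_n$ increase with $n$. Let $d_n$ be the length metric on $X$ lifted from $M_n$. Then (T1) holds, and $\lambda d_n\le d_{n+1}\le Ld_n$. The unit $d_0$-ball around $o$ is covered by $CL^{n\dim M_0}$ balls of $d_0$-radius $L^{-n}$, and each of these lies in a unit $d_n$-ball. After enlarging $L$, we have an expanding tower. The map $\sigma$ of Theorem \ref{thm_tower} descends to homeomorphisms $Q_n\to M_n$ with the required properties.
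\end{proof}

It follows that the chain of fundamental groups is a complete invariant.

\begin{corollary}
Two systems as in Theorem \ref{thm_main}, with deck groups $\Gamma_n$ and $\Gamma_n'$, are conjugate iff some isomorphism $\chi:\bigcup_n\Gamma_n\to\bigcup_n\Gamma_n'$ maps each $\Gamma_n$ onto $\Gamma_n'$.
\end{corollary}

\begin{proof}
A conjugacy lifts to the universal covers and gives such an isomorphism. For the converse we may assume that both systems are algebraic. Choose $n$ such that $\Gamma_n$ realizes all linear parts that occur. By Bieberbach rigidity, $\chi|_{\Gamma_n}$ is conjugation by an affine map $a$, and $\chi$ maps the translations in every $\Gamma_m$ to translations. Each translation in $\Gamma_m$ has a power in $\Gamma_n$, and roots in a nilpotent Lie group are unique. So $\chi$ is conjugation by $a$ on all translations, and hence everywhere. The map $a$ induces the conjugacy.
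\end{proof}

The next theorem shows that no further restriction on the initial manifold exists.

\begin{theorem}\label{thm_real}
Every infra-nilmanifold is the initial space of an algebraic expanding NDS. Hence a closed connected manifold is homeomorphic to the initial space of a system satisfying \eqref{eq_hyp} iff it is homeomorphic to an infra-nilmanifold.
\end{theorem}

\begin{proof}
Let $\Gamma_0\subset G\rtimes F$ be given, and let $\Sigma$ be a finite symmetric generating set of the lattice $\Lambda_0:=\Gamma_0\cap G$. Choose a prime $p$ that does not divide $\#F$, and put
\[
  \Sigma_n:=\{s^{1/p^n}:s\in\Sigma\},\qquad\Gamma_n:=\langle\Gamma_0,\Sigma_n\rangle.
\]
By Hall's theory of isolators \cite[Sec.~2.3]{LRo}, the set $I$ of all $g\in G$ with $g^{p^j}\in\Lambda_0$ for some $j$ is a subgroup, and $\Lambda_0$ has $p$-power index in every finitely generated subgroup of $I$ containing it. Since $\Gamma_0$ normalizes $I$, we have $\Gamma_n\cap G\subset I$. Hence $[\Gamma_n:\Gamma_0]=[\Gamma_n\cap G:\Lambda_0]$ is a power of $p$, and $\Gamma_n$ is discrete and cocompact.

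Suppose that $\gamma\in\Gamma_n$ has prime order $q$. Its linear part is nontrivial, so $q$ divides $\#F$ and $q\ne p$. Then $\gamma$ fixes a point of $\Gamma_n/\Gamma_0$, so it is conjugate to an element of the torsion-free group $\Gamma_0$. This contradiction shows that $\Gamma_n$ is torsion-free.

Take an $F$-invariant Euclidean norm $|\cdot|_0$ and put $|\cdot|_n:=p^n|\cdot|_0$. Only the bound on the diameters needs a proof. The Lie norm $p^n\|\cdot\|_\Sigma$ is at most $1$ on $\Sigma_n$. By Lemma \ref{lem_norm}(iii),(iv), for every $g\in G$ there is $\gamma\in\Gamma_n\cap G$ with $p^n\|\gamma^{-1}g\|_\Sigma\le C$. So the diameters are bounded.
\end{proof}

\begin{example}\label{ex_dl}
Dixmier and Lister \cite{DLi} found a rational nilpotent Lie algebra of dimension $8$ all of whose derivations are nilpotent. Its automorphisms have only roots of unity as eigenvalues, so the associated nilmanifolds admit no expanding map. By Theorem \ref{thm_real}, each of them is nevertheless the initial space of a system satisfying \eqref{eq_hyp}.
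\end{example}

\begin{remark}
If only $\diam M_n\le C\vartheta^n$ with $1\le\vartheta<\lambda$, we can rescale the metric of $M_n$ by $\vartheta^{-n}$ and still obtain a conjugacy to an algebraic system. This fails for $\vartheta=\lambda$. Indeed, take any closed manifold, multiply its distances by $\lambda^n$ at time $n$, and let $f_n$ be the identity.
\end{remark}

The upper bound on the derivatives is needed even on a fixed flat torus.

\begin{example}
We use shears in the manner of the Anosov--Katok method. On $\R^2/\Z^2$ let
\[
  f_n(x,y):=m_n\left(x,\;y+nq_n\sin2\pi x\right),\qquad q_0=1,\quad q_{n+1}=m_nq_n,
\]
where the even integer $m_n$ is so large that $f_n$ expands by a factor of at least $2$. Then $f_0^n$ lifts to $(x,y)\mapsto q_n(x,y+\psi_n(x))$ with $\psi_n(x)=\sum_{j<n}j\sin2\pi q_jx$. Hence $\Gamma_{n+1}$ contains the map
\[
  (x,y)\mapsto\left(x+t,\;y+\psi_{n+1}(x)-\psi_{n+1}(x+t)\right),\qquad t=1/(2q_n).
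\]
The Fourier series of its vertical displacement contains the term $2n\sin2\pi q_nx$. So its uniform distance from the set of translations tends to infinity with $n$. In an algebraic model the groups $\Gamma_n\cong\Z^2$ would act on $\R^2$ by translations. After a linear change of coordinates, a lifted conjugacy would commute with $\Z^2$ and so lie at bounded distance from the identity. All elements of $\bigcup_n\Gamma_n$ would then be uniformly close to translations. Thus the system is not conjugate to an algebraic one.
\end{example}

To determine the topology of $M_0$, an infinite sequence is not needed.

\begin{theorem}\label{thm_one}
Let $M$ be a closed connected Riemannian manifold and $a\ge1$. There is $\lambda_0$ with the following property. Suppose that $M'$ is a closed connected Riemannian manifold of the same dimension with $\diam M'\le1$, and that a $C^1$-map $f:M\to M'$ satisfies $\lambda|v|\le|\rmD f(v)|\le\lambda^a|v|$ for some $\lambda\ge\lambda_0$ and all $v$. Then $M$ is homeomorphic to an infra-nilmanifold.
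\end{theorem}

\begin{proof}
Constants $C$ depend only on $M$ and $a$, and $\lambda$ is large. On the common universal cover $X$, let $d_0$ and $d_1$ be the metrics lifted from $M$ and $M'$. The group $\pi_1(M')$ acts $1$-tamely on $(X,d_1)$. The unit $d_0$-ball is covered by $C\lambda^{a\dim M}$ unit $d_1$-balls. As in \eqref{eq_count}, every subgroup of $\pi_1(M')$ therefore satisfies \eqref{eq_growth} with $R=\sqrt\lambda$ and $E=2a\dim M+1$. Proposition \ref{prop_key}(i) gives a finite-by-nilpotent subgroup $\Lambda$ of index at most $C$. In particular, $\pi_1(M)$ is virtually nilpotent. Let $\rho:\Lambda\to G$ be the map to the Malcev completion of $\Lambda$ modulo torsion, and $\|\cdot\|:=\|\cdot\|_{\rho(S)}$. Here $\dim G$ is the Hirsch length of $\pi_1(M)$.

We show that every map $u:\mathrm{S}^k\to X$ with $2\le k\le\dim M$ is null-homotopic. Triangulate $\mathrm{S}^k$ so that the images of the simplices have $d_1$-diameter at most $1$. For each vertex $v$ choose $\gamma_v\in\Lambda$ with $d_1(u(v),\gamma_vo)\le C$. Extend $v\mapsto\rho(\gamma_v)$ over the skeleta, by coning in logarithmic coordinates centered at the image of a vertex. By Lemma \ref{lem_norm}(i), we obtain $w:\mathrm{S}^k\to G$ with $\|\rho(\gamma_v)^{-1}w(x)\|\le C$ whenever $v$ and $x$ lie in a common simplex. Since $G$ is contractible, $w$ extends to the $(k+1)$-ball.

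Triangulate the ball, refining the triangulation of the boundary, so that $\|w(x)^{-1}w(x')\|\le1$ on each simplex. Send each vertex $x$ to a point $\gamma o$ with $\|\rho(\gamma)^{-1}w(x)\|\le C$, using Lemma \ref{lem_norm}(iv). By Proposition \ref{prop_key}(ii), adjacent vertices are sent to points at $d_1$-distance at most $\sqrt\lambda$, and a boundary vertex $x$ is sent within $d_1$-distance $\sqrt\lambda+C$ of $u(x)$. In the metric $d_0$ these distances are at most $2\lambda^{-1/2}$. Coning along short geodesics of $(X,d_0)$ extends the vertex map to the ball. On the boundary the extension is $C\lambda^{-1/2}$-close to $u$, and hence homotopic to $u$.

By the Hurewicz theorem, $X$ is contractible. So $\pi_1(M)$ is torsion-free, and $M$ is homotopy equivalent to an infra-nilmanifold. A closed manifold with this property is homeomorphic to that infra-nilmanifold, by \cite{FHs} in dimensions other than $3$ and $4$, by \cite[Sec.~11.5]{FQu} in dimension $4$, and by Perelman's geometrization theorem in dimension $3$.
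\end{proof}

We do not know whether the upper bound on $\rmD f$ can be removed from Theorem \ref{thm_one}.

\section{Classification of expansive systems}\label{sec_sue}

In this section we drop differentiability. Following \cite{Ka2}, an NDS is \emph{strongly uniformly expansive (s.u.e.)} if there is $\delta>0$ such that for every $\ep>0$ some $N$ has this property: two points of any $X_n$ whose orbits are $\delta$-close at the times $n,\ldots,n+N$ are $\ep$-close. The sequence $X_\infty$ is \emph{uniformly totally bounded} if, for every $\ep$, the number of $\ep$-balls needed to cover $X_n$ is bounded in $n$. We call it \emph{uniformly locally path-connected} if for every $\ep>0$ there is $\ep'>0$ such that $\ep'$-close points of any $X_n$ are joined by a path of diameter less than $\ep$.

We use Kawan's metrization theorem \cite[Thm.~7.18]{Ka2}. For an equicontinuous s.u.e.\ NDS of surjective maps, it provides metrics $\bar d_n$ on $X_n$ and constants $\alpha>0$, $\lambda>1$ with
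\begin{equation}\label{eq_reddy}
  \bar d_n(x,y)<\alpha\quad\Rightarrow\quad\bar d_{n+1}(f_n(x),f_n(y))\ge\lambda\,\bar d_n(x,y),
\end{equation}
such that the identity maps form an equi-conjugacy between the old and the new metrics.

\begin{theorem}\label{thm_sue}
Let $X_\infty$ be a uniformly totally bounded and uniformly locally path-connected sequence of compact connected metric spaces, with $X_0$ semi-locally simply connected. Let $f_n:X_n\to X_{n+1}$ be equicontinuous open maps. Then $(X_\infty,f_\infty)$ is s.u.e.\ iff it is equi-conjugate to a non-collapsed algebraic expanding NDS.
\end{theorem}

\begin{proof}
Consider first a non-collapsed algebraic system and a sufficiently small $\delta$. If two orbits are $\delta$-close at the times $n,\ldots,n+N$, then one pair of lifts to $G$ realizes all these distances, because $e_{j+1}\le Ce_j$. So the distance at time $n$ is at most $\kappa^{-N}\delta$, and the system is s.u.e. This property is preserved by equi-conjugacies. We prove the converse in three steps, working with the metrics $\bar d_n$.

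\emph{Step 1.} Each $f_n$ is open, and therefore onto. It is locally injective by expansivity. So it is a finite covering. Let $p_0:X\to X_0$ be the universal covering, $p_n:=f_0^n\circ p_0$, and let $\Gamma_n$ be the deck group of $p_n$. For a path $c$ in $X$, let $|c|_n$ be the diameter of $p_n\circ c$. Choose $\eta\in(0,1]$ with $3\eta<\alpha$ such that all loops in $X_0$ of diameter at most $3\eta$ are null-homotopic. We claim:
\begin{enumerate}
\item[(a)] if $|c|_{n+1}\le3\eta$, then $\lambda|c|_n\le|c|_{n+1}$;
\item[(b)] if $|c|_n\le3\eta$ and $p_n\circ c$ is closed, then $c$ is closed.
\end{enumerate}
If $|c|_n\le3\eta$, then (a) follows from \eqref{eq_reddy}. Otherwise some initial segment $c'$ has $|c'|_n=3\eta$, so $|c'|_{n+1}>3\eta$, contrary to the assumption. In (b), we have $|c|_j\le3\eta$ for all $j\le n$ by (a). Then \eqref{eq_reddy} shows successively that $p_j\circ c$ is closed for $j=n-1,\ldots,0$. The loop $p_0\circ c$ is null-homotopic, so $c$ is closed.

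\emph{Step 2.} Call $c$ \emph{$n$-short} if $|c|_n\le\eta$. Define
\[
  d_n(x,y):=\inf\sum_i|c_i|_n,
\]
the infimum taken over all concatenations of $n$-short paths $c_i$ from $x$ to $y$. This is a $\Gamma_n$-invariant pseudometric with path-connected open balls, and $\lambda d_n\le d_{n+1}$ by (a). For $\ep\le\eta$ we have $d_n(x,y)<\ep$ iff $x$ and $y$ are joined by a path with $|c|_n<\ep$. Together with (b), this shows that $d_n$ is a metric inducing the topology of $X$, and that
\begin{equation}\label{eq_sys}
  d_n(x,\gamma x)\ge\eta\quad\mbox{for }\gamma\in\Gamma_n\setminus\{1\}.
\end{equation}
It also shows that the identity maps $(X,d_n)\to(X,d_{n+1})$ are equicontinuous. By uniform local path-connectedness, the quotient of $d_n$ on $X_n$ is equivalent to $\bar d_n$, with moduli independent of $n$.

In an almost optimal concatenation we may merge neighboring paths as long as the sum of their sizes is at most $\eta$. Hence any $x,y$ are joined by at most $2d_n(x,y)/\eta+2$ paths that are $n$-short. This gives the chains required for tameness.

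\emph{Step 3.} Let $\ep\le\eta$. By the assumptions on $X_\infty$ there is $m=m(\ep)$ such that each $X_n$ is covered by $m$ open path-connected sets of diameter at most $\ep$. In particular, $\Gamma_no$ is $m\ep$-dense in $(X,d_n)$. By (b), these sets are evenly covered by $p_n$, and each of their sheets meets at most $m$ sheets. Every sheet has $d_n$-diameter at most $\ep$.

The endpoints of an $n$-short path $c$ are joined by a chain of at most $m$ sheets. Indeed, among the covering sets that meet $p_n\circ c$ there is a chain without repetitions between its endpoints. A path along this chain forms with $p_n\circ c$ a loop of diameter at most $3\eta$, and (b) applies.

Consequently, any $x,y$ are joined by a chain of at most $m(2d_n(x,y)/\eta+2)$ sheets, and a $d_n$-ball of radius $t$ is covered by a number of sheets that depends only on $t$ and $\ep$. So balls are totally bounded. The metric $d_n$ is complete, since $X$ is locally compact and $\Gamma_n$ acts cocompactly by isometries. This proves (T1). Now fix $\ep$ so small that all sheets have $d_{n+1}$-diameter at most $1$. The chain estimate completes the proof of (T2). Each unit $d_n$-ball is covered by boundedly many unit $d_{n+1}$-balls, which gives (T3). Theorem \ref{thm_tower} yields the equi-conjugacy. The model is non-collapsed by \eqref{eq_sys} and the equicontinuity of $\sigma$.
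\end{proof}

\begin{remark}
Let $X_n\equiv M$ be a closed connected topological manifold with any compatible metric. Then the assumptions on $X_\infty$ hold, and the maps of an s.u.e.\ system are open by invariance of domain. So Theorem \ref{thm_sue} covers every equicontinuous s.u.e.\ system on $M$. For a constant sequence of maps, it shows that a connected, locally connected and semi-locally simply connected compact metric space with an open positively expansive map is an infra-nilmanifold, as proved by Hiraide \cite{Hir}.
\end{remark}

In contrast to Example \ref{ex_dl}, a constant state space produces no new manifolds.

\begin{corollary}
A closed connected topological manifold $M$ carries an equicontinuous s.u.e.\ system iff it is homeomorphic to an infra-nilmanifold with an expanding affine endomorphism.
\end{corollary}

\begin{proof}
An expanding map defines an s.u.e.\ system. Conversely, let $\pi_n:M\to Q_n$ be the equi-conjugacy of Theorem \ref{thm_sue}. The homeomorphisms $\pi_n\circ\pi_0^{-1}:Q_0\to Q_n$ are equicontinuous. Since the model is non-collapsed, so are their lifts $h_n:(G,e_0)\to(G,e_n)$. By Bieberbach rigidity there are affine maps $a_n$, with linear parts $\beta_n$, such that $h_n\gamma h_n^{-1}=a_n\gamma a_n^{-1}$ for $\gamma\in\Gamma_0$. For $\gamma\in\Gamma_0\cap G$ this gives $h_n(1)^{-1}h_n(\gamma)=\beta_n'(\gamma)$, where $\beta_n'$ is $\beta_n$ followed by an inner automorphism.

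Let $\gamma$ run through a finite subset of $\Gamma_0\cap G$ whose logarithms span $\g$. Equicontinuity and \eqref{eq_riem} give $|\rmD\beta_n'(v)|_n\le C|v|_0$, and hence $|\rmD\beta_n'(v)|_0\le C\kappa^{-n}|v|_0$. Inner automorphisms act trivially on the quotients of the lower central series, so $\rmD\beta_n$ and $\rmD\beta_n'$ have the same eigenvalues. For large $n$, the map $a_n^{-1}$ therefore induces an expanding affine endomorphism $Q_0\to Q_n\to Q_0$.
\end{proof}

Finally, we consider entropy. We write $h_{\tp}$ for the topological entropy of \cite{KSn}, and $h_{\EM}$ for the metric entropy with respect to the Misiurewicz class $\EM$, as defined in \cite[Sec.~2]{Ka2}. Both are invariant under equi-conjugacy, and $h_{\EM}\le h_{\tp}$ for equicontinuous systems \cite{Ka1}. In \cite{Ka2}, the full variational principle was obtained for expanding maps with a common action on the fundamental group.

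\begin{corollary}
For an s.u.e.\ system as in Theorem \ref{thm_sue}, let $\deg f_0^n$ be the number of sheets of $f_0^n$. Then
\[
  h_{\tp}(f_\infty)=\limsup_{n\to\infty}\frac1n\log\deg f_0^n=\max_{\mu_\infty}h_{\EM}(f_\infty;\mu_\infty),
\]
where the maximum is taken over all invariant sequences of probability measures.
\end{corollary}

\begin{proof}
We may work in the algebraic model. The normalized volumes $\mu_n$ of the $Q_n$ form an invariant sequence, since they all come from Haar measure. For small $\ep$, the first paragraph of the proof of Theorem \ref{thm_sue} shows that $f_0^n$ maps each Bowen-ball of order $n$ and radius $\ep$ bijectively onto an $\ep$-ball of $Q_n$. The curvatures and diameters of the $Q_n$ are bounded. By the Bishop--Gromov inequality, such a Bowen-ball therefore has measure between $c(\ep)/\deg f_0^n$ and $1/\deg f_0^n$, with $c(\ep)>0$. The lower bound shows that $h_{\tp}(f_\infty)$ is at most the growth rate of the degree.

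Cover each $Q_n$ by a bounded number of balls of radius $\ep/3$, and let $\mathcal{P}_n$ be the partition they generate. Again by Bishop--Gromov, the $\delta$-neighborhoods of their boundary spheres have measure at most $C(\ep)\delta$. So $(\mathcal{P}_n)$ belongs to $\EM$. Each element of $\bigvee_{i=0}^nf_0^{-i}\mathcal{P}_i$ lies in a Bowen-ball of radius $\ep$, so this partition has entropy at least $\log\deg f_0^n$. Together with $h_{\EM}\le h_{\tp}$, this proves both equalities.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFT} I.~Benjamini, H.~Finucane, R.~Tessera. \emph{On the scaling limit of finite vertex transitive graphs with large diameter}. arXiv:1203.5624.

\bibitem{BGr} E.~Breuillard, B.~Green. \emph{Approximate groups. I. The torsion-free nilpotent case}. J. Inst. Math. Jussieu 10 (2011), 37--57.

\bibitem{BGT} E.~Breuillard, B.~Green, T.~Tao. \emph{The structure of approximate groups}. Publ. Math. IH\'ES 116 (2012), 115--221.

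\bibitem{BHa} M.~Bridson, A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{CRV} A.~Castro, F.~B.~Rodrigues, P.~Varandas. \emph{Stability and limit theorems for sequences of uniformly hyperbolic dynamics}. arXiv:1709.01652.

\bibitem{CRe} E.~M.~Coven, W.~L.~Reddy. \emph{Positively expansive maps of compact manifolds}. Lecture Notes in Math. 819, Springer, 1980, 96--110.

\bibitem{Dek} K.~Dekimpe. \emph{A users' guide to infra-nilmanifolds and almost-Bieberbach groups}. arXiv:1603.07654.

\bibitem{DLi} J.~Dixmier, W.~G.~Lister. \emph{Derivations of nilpotent Lie algebras}. Proc. Amer. Math. Soc. 8 (1957), 155--158.

\bibitem{EHu} P.~Easo, T.~Hutchcroft. \emph{Uniform finite presentation for groups of polynomial growth}. arXiv:2308.12428.

\bibitem{FHs} F.~T.~Farrell, W.~C.~Hsiang. \emph{Topological characterization of flat and almost flat Riemannian manifolds $M^n$ ($n\ne3,4$)}. Amer. J. Math. 105 (1983), 641--672.

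\bibitem{Fra} J.~Franks. \emph{Anosov diffeomorphisms}. Proc. Sympos. Pure Math. 14 (1970), 61--93.

\bibitem{FQu} M.~Freedman, F.~Quinn. \emph{Topology of 4-Manifolds}. Princeton University Press, 1990.

\bibitem{Gro} M.~Gromov. \emph{Groups of polynomial growth and expanding maps}. Publ. Math. IH\'ES 53 (1981), 53--78.

\bibitem{Hir} K.~Hiraide. \emph{Positively expansive open maps of Peano spaces}. Topology Appl. 37 (1990), 213--220.

\bibitem{Ka1} C.~Kawan. \emph{Metric entropy of nonautonomous dynamical systems}. Nonauton. Stoch. Dyn. Syst. 1 (2013), 26--52.

\bibitem{Ka2} C.~Kawan. \emph{Expanding and expansive time-dependent dynamics}. Nonlinearity 28 (2015), 669--695. Numbering as in arXiv:1410.2199.

\bibitem{KSn} S.~Kolyada, L.~Snoha. \emph{Topological entropy of nonautonomous dynamical systems}. Random Comput. Dynam. 4 (1996), 205--233.

\bibitem{LRa} K.~B.~Lee, F.~Raymond. \emph{Rigidity of almost crystallographic groups}. Contemp. Math. 44 (1985), 73--78.

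\bibitem{LRo} J.~C.~Lennox, D.~J.~S.~Robinson. \emph{The Theory of Infinite Soluble Groups}. Oxford University Press, 2004.

\bibitem{OSY} W.~Ott, M.~Stenlund, L.-S.~Young. \emph{Memory loss for time-dependent dynamical systems}. Math. Res. Lett. 16 (2009), 463--475.

\bibitem{Rag} M.~S.~Raghunathan. \emph{Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem{Shu} M.~Shub. \emph{Endomorphisms of compact differentiable manifolds}. Amer. J. Math. 91 (1969), 175--199.

\bibitem{TTo} R.~Tessera, M.~Tointon. \emph{Balls in groups: volume, structure and growth}. arXiv:2403.02485.

\bibitem{Zam} S.~Zamora. \emph{Limits of almost homogeneous spaces and their fundamental groups}. arXiv:2007.01985.

\end{thebibliography}

\end{document}
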